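\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\U}{\mathbf U}
\newcommand{\bb}{\mathbf b}
\newcommand{\tp}{\widetilde p}

\begin{document}
\title{Global Existence and Vanishing Viscosity Limit for Compressible Elastic Waves in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study small motions of a compressible, isotropic, hyperelastic medium in the plane, with or without viscosity. In three dimensions, Sideris and Agemi proved global existence under a null condition. In two dimensions, the corresponding inviscid results have required either incompressibility or radial symmetry, and each of these removes one of the two wave families. We prove the two-dimensional theorem with both families present. Under three explicit conditions on the stored energy, small solutions are global and obey bounds that are uniform in time and in the viscosity $\mu\in[0,1]$. They converge as $\mu\to0$, uniformly in space and time and at an algebraic rate. Each of the three conditions is necessary for these bounds. The proof uses a multiplier that is tangent to the shear cone, acts as a ghost weight on the pressure cone, and is smoothed at the diffusive scale.
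\end{abstract}

\section{Introduction}

An elastic body carries fast pressure waves and slow shear waves, and its long time behavior depends on how they interact. For a homogeneous hyperelastic material with Newtonian shear viscosity $\mu\ge0$, the planar motion is governed by
\begin{equation}\label{euler}
\begin{cases}
\p_t\varrho+\nabla\cdot(\varrho v)=0,\\
\varrho(\p_tv+v\cdot\nabla v)=\mu\Delta v+\nabla\cdot\big(\varrho\,DW(F)F^\top\big),\\
\p_tF+v\cdot\nabla F=\nabla vF .
\end{cases}
\end{equation}
Here $v$ is the velocity, $F$ is the gradient of the flow map, and $\varrho=1/\det F$ is the density. The material is isotropic, so the stored energy $W$ is a smooth function of $|F|^2$ and $\det F$ near $F=I$.

We work in material coordinates, denoted by $x\in\mathbb R^2$. In terms of the displacement $u(t,x)$, system \eqref{euler} reads
\begin{equation}\label{main}
\p_t^2u=\nabla\cdot\big(DW(F)+\mu\nabla\p_tu\,M\big),
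\end{equation}
where $F=I+\nabla u$ and $M=(\det F)F^{-1}F^{-\top}$. For $\mu=0$ this is the classical system of nonlinear elastic waves.

Our hypotheses concern the energy of plane waves. It is even in the shear variable $w$. Omitting its constant and linear terms, we write
\begin{equation}\label{Phi}
\begin{split}
\Phi(p,w):=W\begin{pmatrix}1+p&0\\ w&1\end{pmatrix}
={}&\frac{c_1^2}2p^2+\frac{c_2^2}2w^2+\frac{q_1}3p^3+\nu pw^2\\
&+\frac{q_2}4p^4+\nu'p^2w^2+\frac{\nu''}4w^4+O(|(p,w)|^5).
\end{split}
\end{equation}
We always assume $c_1>c_2>0$, and we set
\[
q_3=\nu''-\frac{2\nu^2}{c_1^2-c_2^2}.
\]
The \emph{null conditions} are
\begin{equation}\label{null}
q_1=q_2=q_3=0 .
\end{equation}
They say that the speed of a simple plane wave of either family is independent of its amplitude through second order. The coupling coefficient $\nu$ need not vanish. The goal of this paper is to show that \eqref{null} characterizes the materials for which small solutions of \eqref{main} stay bounded in generalized energy norms, uniformly in time and in $\mu$.

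\subsection{A Review of Related Results}

In three dimensions, small elastic waves exist almost globally \cite{John88,KS}, and radial ones break down if the material is genuinely nonlinear \cite{John84}. Sideris \cite{Sideris} and Agemi \cite{Agemi} proved global existence under the complementary condition, which corresponds to $q_1=0$. The incompressible case is due to Sideris and Thomases \cite{ST}.

In two dimensions waves decay only like $t^{-1/2}$, and cubic terms become critical. For scalar quasilinear wave equations, Alinhac \cite{Alinhac} obtained global solutions under quadratic and cubic null conditions by his ghost weight method. For incompressible elastodynamics, almost global existence was shown in \cite{LSZ}. Global existence for the Hookean material was proved by Lei \cite{Lei}, and by another method in \cite{Wang}. In all these problems there is a single wave speed. Systems with several speeds and cubic nonlinearities were treated by Hoshiga and Kubo \cite{HK}. For compressible elastic waves in the plane, Zha \cite{Zha} proved global existence for radial data under a null condition. Radial solutions contain no shear wave. To our knowledge, the problem without symmetry has remained open.

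For fixed $\mu>0$, solutions that are small relative to $\mu$ are global. See \cite{LLZ} for the incompressible system and \cite{HW,QZ} for the compressible one. Bounds uniform in both time and viscosity were proved for incompressible materials by Kessenich \cite{Kessenich} in three dimensions, and by Cai, Lei, Lin and Masmoudi \cite{CLLM} in two. The latter paper is our starting point. For compressible materials, see \cite{CH} for the vanishing shear viscosity limit in three dimensions, and \cite{WX,GWX} for inviscid limits on finite time intervals with a boundary.

\subsection{Difficulties and Key Ideas}

The main difficulty is already present when $\mu=0$. A ghost weight works because the energy flux through a null or spacelike cone has a sign. The shear cone $r=c_2t$ is timelike for pressure waves, so the flux through it has no sign. Yet the energy identity for a highest-order derivative $U$ of $u$ contains a term of size
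\begin{equation}\label{bad}
t^{-1/2}\,|\nabla\cdot U|\,|\nabla U|
\end{equation}
concentrated on that cone. The weighted estimates of Klainerman and Sideris would improve $\nabla\cdot U$, but they cost one more vector field than is available.

Near the shear cone we therefore replace the multiplier $\p_t$ by a small timelike tilt of the scaling field $t\p_t+r\p_r$, whose use as a multiplier goes back to Morawetz \cite{Morawetz}. The resulting energy gives weight $t$ to every component of $\p U$ except the outgoing shear wave. This makes \eqref{bad} critical. Near the pressure cone we use an unbounded ghost weight, in the spirit of \cite{Alinhac,LR}. The price is that the highest-order energy may grow like $t^{C_0}$, where $C_0$ is not small. However, $C_0$ does not depend on the number of derivatives. We remove the growth by a descent, each step of which loses a fixed number of derivatives and gains a fixed power of $t$. Descent schemes of this kind are familiar from \cite{Christodoulou}.

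A second difficulty is that a shear wave drags along a compression of size $w^2$, which acts back on it. We subtract this compression from $\nabla\cdot u$. This is the origin of the term $2\nu^2/(c_1^2-c_2^2)$ in $q_3$.

The third difficulty is the incompatibility of ghost weights with viscosity, identified in \cite{CLLM}. We smooth all weights at the diffusive scale $\sqrt{1+\mu t}$. We also add a second-order term to the multiplier, so that the dissipation is exactly the weighted energy of $\sqrt\mu\,\nabla U$.

To state the results, let $\p=(\p_t,\nabla)$ and
\[
\Omega=x^\perp\cdot\nabla,\quad \widetilde\Omega u=\Omega u-u^\perp,\quad S=t\p_t+r\p_r,\quad\widetilde S=S-1,
\]
\[
E_k(t)=\sum_{|l|+j+i\le k}(1+\mu t)^{|l|}\,\|\p\nabla^l\widetilde S^j\widetilde\Omega^iu(t)\|_{L^2}^2 .
\]
We prescribe Schwartz data $(u,\p_tu)=(u_0,u_1)$ at a time $t_0\ge1$, with
\begin{equation}\label{data}
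\sum_{|l|\le N_0}\|\langle x\rangle^{N_0}\nabla^l(u_0,u_1)\|_{L^2}\le\ep .
\end{equation}
Since \eqref{main} is autonomous, the choice of $t_0$ only fixes the center of $S$.

\begin{thm}\label{thm1}
Assume \eqref{null} and let $k\ge2$. There are $N_0,t_0,\ep_0,C>0$, depending only on $W$ and $k$, with the following property. For all data satisfying \eqref{data} with $\ep\le\ep_0$, and all $\mu\in[0,1]$, equation \eqref{main} has a unique global smooth solution $u=u^\mu$, and
\begin{equation}\label{bounds}
E_k(t)\le C\ep^2,\qquad\|\p u(t)\|_{L^\infty}\le C\ep t^{-1/2}
\end{equation}
for all $t\ge t_0$. Moreover,
\begin{equation}\label{rate}
\|\p(u^\mu-u^0)(t)\|_{L^2}\le C\ep\mu t^C,\qquad
\sup_{t\ge t_0}\|\p(u^\mu-u^0)(t)\|_{L^\infty}\le C\ep\mu^{1/C}.
\end{equation}
\end{thm}

\begin{thm}\label{thm2}
Assume only $q_1=0$. There is $c>0$ such that, for data as above and all $\mu\in[0,1]$, the solution exists and obeys \eqref{bounds} for $t\le e^{c/\ep^2}$. If $\mu\ge e^{-c/\ep^2}$, it is global and obeys \eqref{bounds} for all time.
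\end{thm}

\begin{thm}\label{thm3}
Let $\mu=0$, and let $k$ exceed a certain absolute constant. Suppose that for every $(u_0,u_1)\in C_c^\infty$ and all small $\ep$, the solution with data $\ep(u_0,u_1)$ is global and $\sup_tE_k(t)=O(\ep^2)$. Then \eqref{null} holds.
\end{thm}

\begin{remark}
The compressible Hookean energy
\[
W=\tfrac12|F|^2-\det F+\tfrac\Lambda2(\det F-1)^2
\]
satisfies \eqref{null} for every $\Lambda>0$, because $\Phi$ is quadratic. Its formal limit as $\Lambda\to\infty$ is the system of \cite{CLLM}. Our constants are not uniform in that limit.
\end{remark}

\begin{remark}
The number $N_0$ is large and depends on $c_1,c_2$. We do not consider bulk viscosity. Theorem \ref{thm3} shows that the uniform bound fails without \eqref{null}; it does not describe a singularity.
\end{remark}

Section 2 describes the structure of the equations. Section 3 derives decay estimates from energy bounds. Section 4 contains the two energy estimates, and the theorems are proved in Section 5.

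\section{Equations and Their Basic Properties}

\subsection{The Equations of Motion}

We write $r=|x|$, $\omega=x/r$, $s=r/t$ and $\bp=\omega^\perp\cdot\nabla=r^{-1}\Omega$. Set
\[
p=\nabla\cdot u,\qquad w=\nabla^\perp\cdot u,\qquad J=\det\nabla u .
\]
Since $|F|^2=2+2p+p^2+w^2-2J$ and $\det F=1+p+J$, we have $W=\Psi(p,w,J)$, with $\Psi$ smooth and $\Psi(p,w,0)=\Phi(p,w)$. Hence
\begin{equation}\label{force}
\nabla\cdot DW(F)=\nabla\Psi_p+\nabla^\perp\Psi_w+\nabla\cdot(\Psi_J\operatorname{cof}\nabla u).
\end{equation}
Adding multiples of $p$ and $J$ to $W$ does not change the equation. We may thus assume that $DW(I)=0$, and that $A=D^2W(F)$ takes at $F=I$ the value
\[
A_0(P,P)=c_2^2|P|^2+(c_1^2-c_2^2)(\operatorname{tr}P)^2 .
\]
The linear part of \eqref{force} is $\mathcal Lu=c_1^2\nabla p+c_2^2\nabla^\perp w$.

We use the standard local theory for symmetric hyperbolic and hyperbolic--parabolic systems \cite{Kawashima}. Small Schwartz data give a unique local solution, which remains in the Schwartz class and continues as long as $\|\p u\|_{H^4}$ stays small. On compact time intervals it depends smoothly on the data and on $\mu\in(0,1]$, and continuously on $\mu\in[0,1]$.

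\subsection{Null Conditions and Reformulation}

Define the corrected compression
\[
\tp=p+\nu_*w^2,\qquad\nu_*=\frac{\nu}{c_1^2-c_2^2}.
\]
In algebraic expressions, $O(1)$ denotes a smooth function of $\nabla u$.

\begin{lem}\label{lemN}
Equation \eqref{main} has the form $\p_t^2u-\mathcal Lu-\mu\Delta\p_tu=N$, where
\begin{equation}\label{N}
N=\nabla(\nu w^2+q_1p^2+q_2p^3)+\nabla^\perp(q_3w^3)+R .
\end{equation}
The remainder $R$ is the sum of $\nabla\cdot(\Psi_J\operatorname{cof}\nabla u)$, of $\mu\nabla\cdot(\nabla\p_tu(M-I))$, and of $\nabla$ or $\nabla^\perp$ applied to scalars of the types
\[
O(1)\tp w,\qquad O(1)J,\qquad O(1)p^iw^{4-i}.
\]
Moreover, the cubic form $D^3W(I)$ vanishes on $\omega^\perp\otimes\omega$. If $q_1=0$, it also vanishes on $\omega\otimes\omega$.
\end{lem}

\begin{proof}
The functions $\Psi_p,\Psi_w$ differ from $\Phi_p,\Phi_w$ by $O(1)J$. Up to quartic terms,
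\begin{align*}
\Phi_p-c_1^2p&=\nu w^2+q_1p^2+q_2p^3+2\nu'\tp w^2,\\
\Phi_w-c_2^2w&=(\nu''-2\nu\nu_*)w^3+2(\nu+\nu'p)\tp w .
\end{align*}
This gives \eqref{N}. By isotropy, $W(I+p\,\omega\otimes\omega+w\,\omega^\perp\otimes\omega)=\Phi(p,w)$, which gives the last two assertions.
\end{proof}

\subsection{Commutation Properties}

For $\alpha=(l,j,i)$ put $u^\alpha=\nabla^l\widetilde S^j\widetilde\Omega^iu$. For a scalar $Q$ put $Q^\alpha=\nabla^lS^j\Omega^iQ$, and for a force put $N^\alpha=\nabla^l(S+1)^j\widetilde\Omega^iN$. Then $p^\alpha=\nabla\cdot u^\alpha$, $w^\alpha=\nabla^\perp\cdot u^\alpha$ and $(\nabla Q)^\alpha=\nabla Q^\alpha$.

Translations and rotations are symmetries of \eqref{main}. Scaling fails to be one only through the viscous term, since $S\nabla\p_tu=\nabla\p_t(\widetilde S-1)u$. We obtain two forms of the commuted equation:
\begin{align}
\p_t^2u^\alpha-\mathcal Lu^\alpha-\mu\Delta\p_tu^\alpha&=N^\alpha+\mu\nabla\cdot g_0,\label{com1}\\
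\p_t^2u^\alpha-\nabla\cdot(A\nabla u^\alpha+\mu\nabla\p_tu^\alpha M)&=\nabla\cdot(f+\mu g_0+\mu g_1).\label{com2}
\end{align}
Here $f,g_0,g_1$ are finite linear combinations of the following terms.
\begin{itemize}
\item For $f$: $D^{d+1}W(F)[\nabla u^{\beta_1},\dots,\nabla u^{\beta_d},\cdot\,]$, with $d\ge2$, all $\beta_i\ne0$, and $\sum\beta_i=\alpha$.
\item For $g_0$: $\nabla\p_tu^\beta$, with $\beta=(l,j',i)$ and $j'<j$.
\item For $g_1$: $O(1)\nabla u^{\beta_1}\cdots\nabla u^{\beta_d}\nabla\p_tu^\beta$, with $d\ge1$, $\beta+\sum\beta_i\le\alpha$ and $\beta\neq\alpha$.
\end{itemize}
As in \cite{Kessenich,CLLM}, we shall use the fact that $g_0$ contains fewer scaling fields than $u^\alpha$.

\subsection{Some Notations}

The number $\kappa$ of vector fields is a large multiple of $4$. After $\kappa$, we choose $\delta$ small, $K$ large, $t_0\ge K^4$, and $\ep_1$ small, in this order. Set
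\[
\ell=\sqrt{1+\mu t},\qquad m_\alpha=(\delta\ell)^{|l|}\delta^{2j}.
\]
Then $E_k$ is comparable to $\sum_{|\alpha|\le k}m_\alpha^2\|\p u^\alpha\|^2$, where $\|\cdot\|$ is the $L^2$ norm. We often use $\mu\ell^{-2}\le t^{-1}$ and $\ell^2\le2t$. For $i=1,2$ let
\[
\sigma_i=r-c_it,\qquad\rho_i=(K^2\ell^2+\sigma_i^2)^{1/2},\qquad\rho=\min(\rho_1,\rho_2,t).
\]
For $c_2<c<c_1$, divide the plane into a core, a shear zone and a pressure zone:
\[
\mathcal C=\{s\le c_2/2\},\qquad\mathcal S_c=\{c_2/2\le s\le c\},\qquad\mathcal P_c=\{s\ge c\}.
\]
Finally, let $\bar E_k(t)=\ep^2+\sup_{t_0\le t'\le t}E_k(t')$.

\subsection{Energy Estimate Scenario}

Take $N_0=2\kappa+4$. The equation determines the time derivatives at $t_0$, so all energies below are initially $O(\ep^2)$, uniformly in $\mu$. In Sections 3 and 4 we consider a solution on $[t_0,T)$ with
\begin{equation}\label{boot}
E_{3\kappa/4}(t)\le\ep_1^2,\qquad\ep\le\ep_1 .
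\end{equation}
No constant depends on $\mu$, $T$, $\ep$ or $\ep_1$. Under \eqref{null} we prove two statements.

\medskip\noindent\textbf{The highest-order estimate.} $E_\kappa\le C\ep^2t^{C_0}$, where $C_0$ depends only on $c_1,c_2$.

\medskip\noindent\textbf{The lower-order estimate.} If $E_{k+n}\le C\ep^2t^\gamma$, then $E_k\le C'\ep^2t^{\max(\gamma-1/9,\,0)}$, where $n$ is an absolute constant.

\medskip\noindent For large $\kappa$, these improve \eqref{boot}.

\section{Estimates for the Special Quantities}

In this section constants may depend on $\kappa,\delta,K,t_0$. We write $Q=O_q(t^{-\tau})$ in a region if
\[
m_\alpha\|Q^\alpha\|_{L^q}\lesssim t^{-\tau}\bar E_{|\alpha|+n}^{1/2}\qquad\text{for }|\alpha|+n\le\kappa .
\]
Explicit weights and derivatives are applied after the vector fields. For instance, a bound on $\rho\nabla^2u$ refers to $\rho\nabla^2u^\alpha$. The absolute constant $n$ will be increased finitely many times, and we take $\kappa\ge4n+12$.

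By the Leibniz rule, all factors but one in a differentiated product have order at most $\kappa/2$. Those factors are controlled by \eqref{boot}. Thus
\[
O_\infty(t^{-\tau})\,O_q(t^{-\tau'})=O_q(t^{-\tau-\tau'}).
\]
Each additional spatial derivative gains a factor $\ell^{-1}$. To begin with, $\p u$ is $O_2(1)$ and $O_\infty(1)$.

\subsection{Sobolev-type Inequalities}

Integration along rays and the Sobolev inequality on the circle give
\begin{align}
r|f(x)|^2&\lesssim\sum_{i,j\le1}\|\Omega^if\|\,\|\p_r\Omega^jf\|,\label{sob1}\\
r\rho|f(x)|^2&\lesssim\sum_{i,j\le1}\|\Omega^if\|\big(\|\rho\,\p_r\Omega^jf\|+\|\Omega^jf\|\big).\label{sob2}
\end{align}
We also use
\begin{equation}\label{sob3}
\|f\|_{L^\infty}\lesssim\|f\|^{1/20}\|\nabla f\|_{H^1}^{19/20}.
\end{equation}
As in \cite{KS}, time derivatives are eliminated by the identities
\begin{equation}\label{ident}
\p_t=t^{-1}S-s\p_r,\qquad\p_t^2=s^2\p_r^2+t^{-1}(\p_t-s\p_r)\widetilde S .
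\end{equation}
The linear viscous terms in \eqref{com1} gain $\mu\ell^{-2}$, so they are $O_2(t^{-1})$. Therefore
\begin{equation}\label{ell}
\mathcal Lu-s^2\p_r^2u+N=(1+s)\,O_2(t^{-1}).
\end{equation}

\begin{lem}\label{lemcore}
We have $\p u=O_\infty(t^{-1/2})$ and $u=O_2(t^{1/2})$ on $\mathbb R^2$, and $\bp u=O_\infty(t^{-5/4})$ outside $\mathcal C$. In $\mathcal C$,
\[
\nabla\p u=O_2(t^{-1}),\qquad\p u=O_\infty(t^{-19/20}),\qquad\nabla u=O_2(t^{-1/4}).
\]
\end{lem}

\begin{proof}
Let $\zeta(s)$ be a cutoff equal to $1$ on $\mathcal C$ and supported in $s\le3c_2/4$. Integration by parts gives
\[
\|\zeta\mathcal LU\|^2\ge c_2^4\|\zeta\nabla^2U\|^2-Ct^{-1}\|\nabla U\|\,\|\zeta\nabla^2U\| .
\]
Put $X_k=\sum_{|\alpha|\le k}m_\alpha\|\zeta\nabla^2u^\alpha\|$. The elastic part of $N$ is $O(1)\nabla u\nabla^2u$, and its viscous part is $O_2(t^{-1})$. Since $s^2\le\frac9{16}c_2^2$ on the support of $\zeta$, equation \eqref{ell} and Sobolev embedding yield
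\[
X_k\lesssim t^{-1}\bar E_{k+n}^{1/2}+\ep_1X_k+E_k^{1/2}X_{[k/2]+2}.
\]
For $4\le k\le\kappa/2+2$, the last two terms are absorbed. Inserting the result in the last term gives $X_k\lesssim t^{-1}\bar E_{k+n}^{1/2}$ for all $k$ in question. By \eqref{ident}, $\nabla(\zeta\p u)=O_2(t^{-1})$. Then \eqref{sob3} gives the $L^\infty$ bound in $\mathcal C$. Outside $\mathcal C$, \eqref{sob1} gives $\p u=O_\infty(t^{-1/2})$.

Next we bound $m_\alpha\|u^\alpha\|$. If $l\ne0$, it is at most $C\ell E_{|\alpha|}^{1/2}$. If $l=0$, we apply Duhamel's formula to \eqref{com1}. The linear energy is nonincreasing at each frequency, so a homogeneous solution with data $(U_0,U_1)$ satisfies
\[
|\widehat U|\lesssim|\widehat U_0|+\min(t,|\xi|^{-1})|\widehat U_1| .
\]
The data thus contribute at most $C\|U_0\|+Ct^{1/2}\|U_1\|_{\dot H^{-1/2}}\lesssim\ep t^{1/2}$. The right side of \eqref{com1} is the divergence of a field that is $O_2(t^{-1/2})$. Hence $u=O_2(t^{1/2})$.

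Finally, $\|\zeta\nabla U\|^2\lesssim\|U\|\,\|\nabla(\zeta^2\nabla U)\|$ gives $\nabla u=O_2(t^{-1/4})$ in $\mathcal C$. Outside $\mathcal C$, \eqref{sob1} gives $u=O_\infty(t^{-1/4})$, and $\bp=r^{-1}\Omega$.
\end{proof}

\subsection{Estimate of the Good Quantities}

\begin{lem}\label{lemgood}
For every $c\in(c_2,c_1)$,
\begin{gather*}
\tp=O_\infty(t^{-9/8}),\quad\nabla\tp=O_2(t^{-1}),\quad p=O_\infty(t^{-1})\quad\text{in }\mathcal S_c,\\
w=O_\infty(t^{-9/8})\quad\text{in }\mathcal P_c .
\end{gather*}
Moreover, $R=O_2(t^{-9/8})$ on $\mathbb R^2$.
\end{lem}

\begin{proof}
Let $H(\tau)$ be the statement that, for every $c$, we have $\tp=O_\infty(t^{-\tau})$ in $\mathcal S_c$ and $w=O_\infty(t^{-\tau})$ in $\mathcal P_c$. Lemma \ref{lemcore} gives $H(1/2)$.

We first show that $H(\tau)$ implies
\begin{equation}\label{Rtau}
R=O_2(t^{-\min(\tau,6/5)}).
\end{equation}
The viscous and quartic terms in $R$ are $O_2(t^{-3/2})$. In $\mathcal C$, every quadratic expression in $\nabla u$ is $O_2(t^{-6/5})$. Outside $\mathcal C$ we have $\tp w=O_2(t^{-\tau})$. The remaining terms are Jacobians, and they remain so after commutation. Each term of $J^\alpha$ contains a factor $\bp u^\beta$, and
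\[
|\nabla\cdot(\psi\operatorname{cof}\nabla U)|\lesssim|\nabla\psi||\bp U|+|\bp\psi||\nabla U| .
\]
By Lemma \ref{lemcore}, these terms are $O_2(t^{-5/4})$ outside $\mathcal C$. This proves \eqref{Rtau}.

Now assume $H(\tau)$ with $1/2\le\tau\le1$. Outside $\mathcal C$, up to terms $r^{-1}O_2(1)$, we have
\[
\p_r^2u=\omega\p_rp+\omega^\perp\p_rw,\qquad\mathcal Lu=c_1^2\omega\p_rp+c_2^2\omega^\perp\p_rw .
\]
The cubic terms in \eqref{N} are $O_2(t^{-1})$. The two components of \eqref{ell} are therefore
\begin{align}
(c_2^2-s^2)\p_rw&=(1+s)O_2(t^{-\tau}),\label{kw}\\
(c_1^2-s^2)\p_rp+\p_r(\nu w^2+q_1p^2)&=(1+s)O_2(t^{-\tau}).\label{kp}
\end{align}
By \eqref{kw}, $\nabla w=O_2(t^{-\tau})$ in $\mathcal P_c$. In $\mathcal S_c$ we have $p^2=O_2(t^{-\tau})$, and the choice of $\nu_*$ gives
\[
(c_1^2-s^2)\p_r\tp=(c_1^2-s^2)\p_rp+\nu\p_r(w^2)+2\nu_*w\,(c_2^2-s^2)\p_rw .
\]
Hence $\nabla\tp=O_2(t^{-\tau})$ in $\mathcal S_c$. The same bound holds in $\mathcal C$ by Lemma \ref{lemcore}.

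Let $\zeta(s)$ equal $1$ for $s\le c$ and have support in $s<c_1$. Then
\[
\|\zeta\tp^{\,\alpha}\|^2=-\int u^\alpha\cdot\nabla(\zeta^2\tp^{\,\alpha})+\nu_*\int\zeta^2\tp^{\,\alpha}(w^2)^\alpha .
\]
Since $u=O_2(t^{1/2})$ and $w^2=O_2(t^{-1/2})$, we get $\zeta\tp=O_2(t^{1/4-\tau/2})$. Inequality \eqref{sob1} now yields $\tp=O_\infty(t^{-3/8-3\tau/4})$ in $\mathcal S_c$. The same argument applies to $w=\nabla^\perp\cdot u$ in $\mathcal P_c$.

Thus $H(\tau)$ implies $H(\frac38+\frac34\tau)$. Taking $\tau=\frac12,\frac34,\frac{15}{16},1$ in turn, we reach $H(9/8)$. All the assertions follow.
\end{proof}

\subsection{Weighted $L^2$ and $L^\infty$ Estimates}

No null condition has been used so far.

\begin{lem}\label{lemdecay}
If $q_1=0$, then $\rho\nabla\p u=O_2(1)$, and $(t\rho)^{1/2}\p u=O_\infty(1)$ outside $\mathcal C$.
\end{lem}

\begin{proof}
We use \eqref{kw} and \eqref{kp} with $\tau=1$. The first gives $\sigma_2\p_rw=O_2(1)$. In $\mathcal P_c$ we have $w^2=O_2(t^{-9/8})$, so the second gives $\sigma_1\p_rp=O_2(1)$. In $\mathcal S_c$, the formula $p=\tp-\nu_*w^2$ gives $\sigma_2\p_rp=O_2(1)$. Also $\ell\nabla^2u=O_2(1)$, and angular derivatives gain $r^{-1}$. Together with Lemma \ref{lemcore}, this shows $(1+s)\rho\nabla^2u=O_2(1)$. Now apply \eqref{ident} and \eqref{sob2}.
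\end{proof}

\section{Energy Estimate}

Throughout this section $q_1=0$.

\subsection{The Multiplier}

In this subsection and the next, the constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $c_1,c_2$. A constant $C_\kappa$ may also depend on $\kappa$. The symbol $\ep'$ denotes $\ep_1$ times a constant depending on $W,\kappa,\delta,K,t_0$.

Fix $c_2<c'<c''<\min(c_1,\frac32c_2)$. Let $\chi(s)$ and $\chi_0(s)$ be smooth, with values in $[0,1]$, such that
\begin{gather*}
\chi=1\ \text{ for }s\le c',\qquad\chi=0\ \text{ for }s\ge c'',\\
\chi_0=0\ \text{ for }s\le c_2/2,\qquad\chi_0=1\ \text{ for }s\ge3c_2/4 .
\end{gather*}
Write $\mathcal S=\mathcal S_{c''}$ and $\mathcal P=\mathcal P_{c''}$. Define
\[
\theta=\chi t+(1-\chi)\frac{t^2}{\rho_1-\sigma_1},\qquad\phi=\chi_0(\rho_2+\sigma_2),\qquad\bb=\chi(r-\phi)\omega,
\]
\[
Y=\theta\p_t+\bb\cdot\nabla=\theta L,\qquad L=\p_t+h\p_r,\qquad\lambda^2=\min(\rho_2/t,1).
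\]
For $3c_2/4\le s\le c'$ we have $\theta=t$ and $h=c_2-\rho_2/t$. Elsewhere $\lambda\sim1$. Using $K^2\mu/\rho_i\le\min(1,\rho_i/t)$, one checks directly that
\begin{gather}
\theta\gtrsim t,\qquad c_2^2-h^2\sim\lambda^2,\qquad|\nabla(h\omega)|\lesssim t^{-1},\qquad\frac\mu\ell\le\frac\ell t\le\frac{\lambda^2}K,\label{Y1}\\
|\p\theta|+|\p\bb|+\frac\theta t\lesssim\frac{\theta\lambda^2}{K\ell},\label{Y2}\\
Y=S\ \text{ in }\mathcal C,\qquad Y=\frac\theta tS+O(\theta\lambda^2)\p_r\ \text{ for }s\le2c_1.\label{Y3}
\end{gather}
For $s\le c''$ we have $\theta\sim t$ and $|\p\theta|+|\p\bb|\lesssim1$. In $\mathcal P$, the identity $(\rho_1-\sigma_1)(\rho_1+\sigma_1)=K^2\ell^2$ gives
\begin{equation}\label{Y4}
\p_r\theta=\theta/\rho_1,\qquad\p_t\theta=-c_1\theta/\rho_1+O(\theta/t).
\end{equation}

For a vector field $V$ put
\begin{align*}
[V]^2&=|LV|^2+|\nabla\cdot V|^2+|\bp V|^2+\lambda^2|\p V|^2,\\
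\langle V\rangle^2&=\mathbf 1_{\mathcal P}\big(|\nabla V+c_1^{-1}V_t\otimes\omega|^2+|V_t\cdot\omega^\perp|^2\big),\\
\mathfrak n(V)^2&=t^{-1}[V]^2+\rho_1^{-1}\langle V\rangle^2,
\end{align*}
and $[\nabla V]^2=\sum_k[\p_kV]^2$. A matrix is \emph{admissible for $V$} if it is a linear combination, with bounded coefficients, of $V_t\otimes\omega$, $V_r\otimes\omega$ and $\bp V\otimes\omega^\perp$. Let
\[
a=\sum_{|\beta|\le\kappa/2+2}m_\beta|\p u^\beta| .
\]
A \emph{perturbation} is a bilinear form on matrices that is a finite linear combination of the forms $m_\beta D^3W(I)[\nabla u^\beta,\cdot,\cdot\,]$, $|\beta|\le\kappa/2+2$, plus a form bounded by a constant times $a^2$. Examples are $A-A_0$, $SA$ and $\p_kA$.

\begin{lem}\label{lemB}
We have $a\le\ep'\lambda/\ell$ and $\mu a\le\ep'\lambda^2$. Let $B$ be a perturbation, and let $P,P'$ be admissible for $V,V'$. Then
\begin{align}
|B(P,P')|&\le\ep'\ell^{-1}[V][V']&&\text{everywhere},\label{B1}\\
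\lambda^2|B(P,P')|&\le\ep'\,\mathfrak n(V)\,\mathfrak n(V')&&\text{outside }\mathcal C.\label{B2}
\end{align}
\end{lem}

\begin{proof}
In $\mathcal S$, Lemma \ref{lemdecay} gives $a\le\ep'/(t\lambda)\le\ep'\lambda/\ell$. The distance of $P$ from the line $\mathbb R\,\omega^\perp\otimes\omega$ is $O([V])$, and $|P|\lesssim[V]/\lambda$. The distance of $m_\beta\nabla u^\beta$ from that line is at most $\ep'/t$, by the bounds on $p$ and $\bp u$. Since $D^3W(I)$ vanishes on the line,
\[
|B(P,P')|\le\ep'\Big(\frac1{t\lambda^2}+\frac1{t^2\lambda^4}\Big)[V][V'] .
\]
As $t\lambda^2\ge\ell$, both estimates follow in $\mathcal S$.

Outside $\mathcal S$ we have $\lambda\sim1$ and $a\le\ep't^{-1/2}$. This gives the bound on $a$ and \eqref{B1}. In $\mathcal P$ we use the line $\mathbb R\,\omega\otimes\omega$, on which $D^3W(I)$ vanishes because $q_1=0$. The distances of $P$ and $m_\beta\nabla u^\beta$ from it are $O(\langle V\rangle)$ and at most $\ep'/t$, respectively. Since $a\le\ep'((t\rho_1)^{-1/2}+t^{-1})$ there, \eqref{B2} follows. The bound on $\mu a$ comes from \eqref{Y1}.
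\end{proof}

\subsection{Highest-order Energy Estimate}

\begin{prop}\label{proptop}
We have $E_\kappa(t)\le C\ep^2t^{C_0}$, where $C_0$ depends only on $c_1$ and $c_2$.
\end{prop}

\begin{proof}
Let $U=m_\alpha u^\alpha$ with $|\alpha|\le\kappa$, and let $\U$ be the collection of all these fields. We include the factor $m_\alpha$ in $f,g_0,g_1$. Until Step 5 the weights $m_\alpha$ are frozen, that is, not differentiated in time. We test \eqref{com2} against
\[
\mathcal MU=YU+\frac\chi2U-\frac{\mu\theta}2\Delta U .
\]

Let $\eta$ denote a number that can be made arbitrarily small by the choice of $\delta,K,t_0,\ep_1$. An integrand is \emph{negligible} if it is bounded by
\[
\eta\big(\mu\theta[\nabla\U]^2+\theta\,\mathfrak n(\U)^2+t^{-2}|\U|^2\big).
\]
Three kinds of terms are negligible:
\begin{itemize}
\item[(a)] $\eta\mu\theta\big([\nabla\U]+\ell^{-1}[\U]\big)^2$, since $\mu\ell^{-2}\le t^{-1}$.
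\item[(b)] $C_\kappa\mu\big(|\p\theta|+|\p\bb|+\theta/t\big)\big(|\p\U|+\mu|\nabla\p\U|\big)|\nabla\p\U|$, by \eqref{Y2} and (a).
\item[(c)] $\psi B(P,P')$, where $B$ is a perturbation, $P,P'$ are admissible for members of $\U$, $|\psi|\lesssim\theta\lambda^2$, and $|\psi|\lesssim1$ in $\mathcal C$. This follows from Lemma \ref{lemB}.
\end{itemize}

\medskip\noindent\emph{Step 1: the energy.} Define
\[
e(U)=\tfrac12|U_t|^2+hU_t\cdot U_r+\tfrac12A(\nabla U,\nabla U).
\]
With $A_0$ in place of $A$, twice this quantity equals
\[
|LU|^2+(c_2^2-h^2)|U_r|^2+c_2^2|\bp U|^2+(c_1^2-c_2^2)|\nabla\cdot U|^2 .
\]
Hence $e(U)\sim[U]^2$, by \eqref{Y1} and \eqref{B1}. Set
\begin{align*}
\mathcal E(U)={}&\int\theta\Big(e(U)-\frac\mu2U_t\cdot\Delta U+\frac{\mu^2}4\sum_k\nabla\p_kU\,M:\nabla\p_kU\Big)\\
&+\int\Big(\frac\chi2U_t\cdot U+\frac{C_1}t|U|^2\Big).
\end{align*}
We claim that, for $C_1$ large depending on $c_1,c_2$,
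\begin{equation}\label{coerc}
\mathcal E(U)\sim\int\theta\big([U]^2+\mu^2|\nabla^2U|^2\big)+t^{-1}\|U\|^2 .
\end{equation}
In the two cross terms write $U_t=LU-hU_r$. Integration by parts gives
\begin{gather*}
\Big|\int\theta hU_r\cdot\Delta U\Big|\lesssim\int|\nabla\bb||\nabla U|^2,\qquad\Big|\int\chi hU_r\cdot U\Big|\lesssim t^{-1}\|U\|^2,\\
\Big|\int\theta\big(|\nabla^2U|^2-|\Delta U|^2\big)\Big|\lesssim\int|\nabla\theta||\nabla U||\nabla^2U| .
\end{gather*}
The first and third contribute $O(K^{-1})$ times the right side of \eqref{coerc}, by \eqref{Y2}. The form $\frac12|y|^2-\frac12y\cdot z+\frac14|z|^2$ is positive definite. Applying it to $y=LU$ and $z=\mu\Delta U$ proves \eqref{coerc}.

The same substitution for $U_t$ gives
\begin{equation}\label{zero}
\frac d{dt}\frac{\|U\|^2}t\lesssim\frac{\|U\|\,\|LU\|}t+\frac{\|U\|^2}{t^2}\lesssim\frac{\mathcal E(U)}t .
\end{equation}

\medskip\noindent\emph{Step 2: the hyperbolic terms.} Let $\Sigma=A\nabla U$. Integration by parts yields
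\begin{equation}\label{hyp}
\begin{split}
\int(U_{tt}-\nabla\cdot\Sigma)\cdot\Big(YU+\frac\chi2U\Big)
={}&\frac d{dt}\int\Big(\theta e(U)+\frac\chi2U_t\cdot U\Big)+\int\mathcal Q\\
&-\frac12\int(YA)(\nabla U,\nabla U)\\
&+\frac12\int U\cdot(\Sigma\nabla\chi-\chi_tU_t),
\end{split}
\end{equation}
where
\begin{align*}
\mathcal Q={}&-\tfrac12\theta_t\big(|U_t|^2+\Sigma:\nabla U\big)+U_t\cdot\Sigma\nabla\theta-U_t\cdot(\bb_t\cdot\nabla U)\\
&+\Sigma:(\nabla U\nabla\bb)+\tfrac12(\nabla\cdot\bb-\chi)\big(|U_t|^2-\Sigma:\nabla U\big).
\end{align*}
On the support of $\p\chi$ we have $\lambda\sim1$ and $|\p\chi|\lesssim1/t$. Thus the last integral in \eqref{hyp} is $O(\mathcal E(U)/t)$. For the same reason, the later terms $U\cdot G\nabla\chi$, with $G$ a viscous stress or one of $f,\mu g_0,\mu g_1$, are negligible. We do not mention them again.

The term with $YA$ is negligible for $s\le2c_1$, by \eqref{Y3} and (c). For $s\ge2c_1$ it is negligible because $|\p_tA|\le\ep'/t$. By (c) we may also replace $A$ by $A_0$ in $\mathcal Q$. We examine the resulting form region by region.

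For $Y=S$ and $\chi=1$, the form $\mathcal Q$ vanishes identically. This covers $\mathcal C$. For $c_2/2\le s\le3c_2/4$ and for $c'\le s\le c''$, we have $|\mathcal Q|\lesssim|\p U|^2\lesssim[U]^2$.

For $3c_2/4\le s\le c'$, we have $Y=S-\phi\p_r$, with
\[
|\phi_r|\le2,\qquad\phi_t=-c_2\phi_r+O(\lambda^2),\qquad\phi/r=O(\lambda^2).
\]
Only $-\phi\p_r$ contributes, and we find
\begin{align*}
\mathcal Q={}&-\frac{\phi_r}2\Big(|U_t+c_2U_r|^2+(c_1^2-c_2^2)(U_r\cdot\omega)^2\Big)\\
&+\frac{\phi_r}2A_0(\bp U\otimes\omega^\perp,\bp U\otimes\omega^\perp)+O(\lambda^2|\p U|^2).
\end{align*}
Since $U_t+c_2U_r=LU+O(\lambda^2)U_r$ and $U_r\cdot\omega=\nabla\cdot U-\bp U\cdot\omega^\perp$, this is again $O([U]^2)$.

In $\mathcal P$, \eqref{Y4} gives
\[
\mathcal Q=\frac{c_1\theta}{2\rho_1}\Big(A_0(P_0,P_0)+\Big(1-\frac{c_2^2}{c_1^2}\Big)(U_t\cdot\omega^\perp)^2\Big)+O\Big(\frac\theta t[U]^2\Big),
\]
where $P_0=\nabla U+c_1^{-1}U_t\otimes\omega$. Altogether, up to negligible terms,
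\begin{equation}\label{Q}
\mathcal Q\ge c_0\frac\theta{\rho_1}\langle U\rangle^2-O\Big(\frac\theta t[U]^2\Big),\qquad c_0=c_0(c_1,c_2)>0 .
\end{equation}

\medskip\noindent\emph{Step 3: the viscous terms.} For any matrix field $G$, two integrations by parts give
\begin{equation}\label{I1}
\int\theta(\nabla\cdot G)\cdot\Delta U=\sum_k\int\theta\,\p_kG:\nabla\p_kU+O\Big(\int|\nabla\theta||G||\nabla^2U|\Big).
\end{equation}
Write $\simeq$ for equality up to integrals of negligible terms. The four remaining products from the left side of \eqref{com2} are
\begin{align*}
-\mu\int\nabla\cdot(\nabla U_tM)\cdot\Big(YU+\frac\chi2U\Big)&\simeq\mu\int\theta\,\nabla U_t:L\nabla U,\\
-\frac\mu2\int\theta\,U_{tt}\cdot\Delta U&\simeq-\frac\mu2\frac d{dt}\int\theta\,U_t\cdot\Delta U-\frac\mu2\int\theta|\nabla U_t|^2,\\
\frac\mu2\int\theta(\nabla\cdot\Sigma)\cdot\Delta U&\simeq\frac\mu2\sum_k\int\theta A(\nabla\p_kU,\nabla\p_kU),\\
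\frac{\mu^2}2\int\theta\,\nabla\cdot(\nabla U_tM)\cdot\Delta U&\simeq\frac{\mu^2}4\frac d{dt}\sum_k\int\theta\,\nabla\p_kU\,M:\nabla\p_kU .
\end{align*}
Here the errors containing $\p\theta$, $\p\bb$ or $\chi$ are of type (b). The others are of type (a), by Lemma \ref{lemB}. In the first line we use $|M-I|\le\ep'\lambda$. In the third we apply \eqref{B1} to $\p_kA$. In the fourth we use $\mu|\p M|\le\ep'\lambda^2$.

The time derivatives above belong to $\frac d{dt}\mathcal E(U)$. The other terms add up exactly to
\begin{equation}\label{diss}
\mu\sum_k\int\theta\,e(\p_kU)\sim\mu\int\theta[\nabla U]^2 .
\end{equation}

\medskip\noindent\emph{Step 4: the sources.} We move $Y$ onto the source by the identity
\begin{equation}\label{I2}
\begin{split}
\int(\nabla\cdot G)\cdot\Big(YU+\frac\chi2U\Big)={}&-\frac d{dt}\int\theta\,G:\nabla U\\
&+\int\Big(YG:\nabla U+G:P-\frac12U\cdot G\nabla\chi\Big),
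\end{split}
\end{equation}
where $P=(\theta_t+\nabla\cdot\bb-\frac\chi2)\nabla U-U_t\otimes\nabla\theta-\nabla U\nabla\bb$. Since $\theta$ and $\bb$ are radial, $P$ is $|\p\theta|+|\p\bb|+\theta/t$ times an admissible matrix.

\emph{The source $f$.} No factor in $f$ has order $\kappa$, and at most one has order above $\kappa/2$. Hence each of $f$, $Sf$ and $\p_kf$ is a sum of terms $B(\nabla V,\cdot\,)$, with $B$ a perturbation and $V\in\U$. Apply \eqref{I2} with $G=f$. By \eqref{B1}, the term under $d/dt$ is at most $\eta\int\theta[\U]^2$. The other terms are of type (c), by \eqref{Y3}. For $s\ge2c_1$ we replace \eqref{Y3} by the bound $|\p_tf|\le\ep't^{-1}|\p\U|$. The product with $\mu\theta\Delta U$ is negligible by \eqref{I1}, \eqref{B1}, (a) and (b).

\emph{The sources $g_1$ and $(1-\chi)g_0$.} The definition of $m_\alpha$ gives
\begin{equation}\label{g0}
\begin{gathered}
|g_0|\le C_\kappa\delta\ell^{-1}|\p\U|,\qquad|\nabla g_0|\le C_\kappa\delta\ell^{-1}|\nabla\p\U|,\\
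\delta^{-2}|g_0|+|Sg_0|\le C_\kappa|\nabla\p\U| .
\end{gathered}
\end{equation}
In $g_1$ the factor $\nabla\p_tu^\beta$ has $|\beta|<\kappa$, so it gains $\ell^{-1}$. Thus $|g_1|$ and $|\nabla g_1|$ are bounded by constant multiples of $a\ell^{-1}|\p\U|$ and $a\ell^{-1}(|\nabla\p\U|+\ell^{-1}|\p\U|)$, respectively. Since $\lambda\sim1$ where $\chi\ne1$, the field $G=g_1+(1-\chi)g_0$ satisfies
\begin{equation}\label{Gcond}
|G|\le\eta\lambda\ell^{-1}|\p\U|,\qquad\mu|\nabla G|\le\eta\lambda^2\big(|\nabla\p\U|+\ell^{-1}|\p\U|\big).
\end{equation}
By \eqref{Y2}, $|\nabla YU|+\chi|\nabla U|\lesssim\theta([\nabla U]+\ell^{-1}[U])$. Hence $\mu G:(\nabla YU+\frac\chi2\nabla U)$ and $\mu^2\theta(\nabla\cdot G)\cdot\Delta U$ are of type (a).

\emph{The source $\chi g_0$.} Apply \eqref{I2} with $G=\mu\chi g_0$. By \eqref{g0} and \eqref{Y1}, $|G|\le\eta\lambda^2|\p\U|$. So the term under $d/dt$ is at most $\eta\int\theta[\U]^2$. By \eqref{Y3} and \eqref{g0},
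\[
|YG|\le C_\kappa\mu\Big(\frac\theta t+\frac{\delta\theta\lambda^2}\ell\Big)|\nabla\p\U| .
\]
Therefore $YG:\nabla U$ and $G:P$ are of types (a) and (b). Finally, $|\nabla G|\le\eta\lambda^2|\nabla\p\U|$, so $\mu\theta(\nabla\cdot G)\cdot\Delta U$ is of type (a).

\medskip\noindent\emph{Step 5: conclusion.} Differentiating $m_\alpha^2$ produces $|l|\mu\ell^{-2}\mathcal E(U)$. If $l\ne0$, then $U=\delta\ell\,\p_kV$ for some $V\in\U$. By \eqref{coerc}, this term is at most
\[
C_\kappa\int\Big(\delta^2\mu\theta[\nabla V]^2+\frac{\mu^2\theta}t|\nabla^2U|^2+\frac{\delta^2}t|\nabla V|^2\Big),
\]
which is negligible. The same differentiation in the small correction terms of Step 4 costs at most $\kappa\eta t^{-1}\int\theta[\U]^2$.

Let $\mathcal E_\kappa$ be $\sum_{U\in\U}\mathcal E(U)$ plus those corrections. It is comparable to the uncorrected sum. The positive terms in \eqref{Q} and \eqref{diss} absorb the corresponding parts of all negligible terms. With \eqref{zero}, we obtain
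\[
\frac d{dt}\mathcal E_\kappa\le\frac{C_0}t\mathcal E_\kappa .
\]
Every term whose constant depends on $\kappa$ was negligible, so $C_0$ depends only on $c_1,c_2$. Since $\theta\lambda^2\gtrsim1$, we have $E_\kappa\le C\mathcal E_\kappa$. The proposition follows.
\end{proof}

\subsection{Lower-order Energy Estimate}

Constants may again depend on $\kappa,\delta,K,t_0$.

\begin{prop}\label{proplow}
For $k+n\le\kappa$,
\begin{equation}\label{low}
E_k(t)\lesssim\ep^2+\frac{\bar E_{k+n}(t)}t+\int_{t_0}^t\Big(\frac{\bar E_{k+n}}{t'^{\,9/8}}+(|q_2|+|q_3|)\frac{\ep_1^2E_k}{t'\,\ell(t')}\Big)dt' .
\end{equation}
\end{prop}

\begin{proof}
Let $U=m_\alpha u^\alpha$ with $|\alpha|\le k$. Test \eqref{com1} against $U_t-\frac\mu2\Delta U$, with $m_\alpha$ frozen as before. The left side gives the time derivative of
\[
\int\Big(\frac12|U_t|^2+\frac12A_0(\nabla U,\nabla U)-\frac\mu2U_t\cdot\Delta U+\frac{\mu^2}4|\Delta U|^2\Big),
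\]
which is comparable to $\|\p U\|^2+\mu^2\|\Delta U\|^2$. It also gives a dissipation comparable to $\mu\|\nabla\p U\|^2$. Let $D$ be the total dissipation over $|\alpha|\le k$. By \eqref{g0}, the source $g_0$ contributes at most $C_\kappa\delta D$. As in Step 5 above, differentiating the weights contributes at most $C_\kappa(\delta^2+t^{-1})D$. Both are absorbed.

It remains to treat $N$. Since $\ell N=O_2(t^{-1/2})$ and $\ell\Delta u=O_2(1)$, its product with $\mu\Delta U$ is $O(t^{-3/2}\bar E_{k+n})$. For its product with $U_t$ we use \eqref{N}. By Lemma \ref{lemgood}, the remainder $R$ contributes $O(t^{-9/8}\bar E_{k+n})$. For the coupling term,
\[
\int\nabla(w^2)^\alpha\cdot\p_tu^\alpha=-\int(w^2)^\alpha\,\p_t\tp^{\,\alpha}+\frac{\nu_*}2\frac d{dt}\|(w^2)^\alpha\|^2 .
\]
In $\mathcal C\cup\mathcal S$ we have $\p_t\tp=O_2(t^{-1})$, by \eqref{ident}, and $w^2=O_2(t^{-1/2})$. In $\mathcal P$ we have $\p_t\tp=O_2(1)$ and $w^2=O_2(t^{-9/8})$. So the first term on the right contributes $O(t^{-9/8}\bar E_{k+n})$. The second gives the boundary term $t^{-1}\bar E_{k+n}$, and an error $O(t^{-2}\bar E_{k+n})$ from the weight.

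For the cubic pressure term, write $(p^3)^\alpha=3p^2p^\alpha+\Pi$ when $\alpha\ne0$. Every factor in $\Pi$ has order below $|\alpha|$, and
\[
\int\nabla(p^3)^\alpha\cdot\p_tu^\alpha=-\frac32\frac d{dt}\int p^2(p^\alpha)^2+3\int p\,\p_tp\,(p^\alpha)^2+\int\nabla\Pi\cdot\p_tu^\alpha .
\]
For $\alpha=0$ the left side equals $-\frac14\frac d{dt}\int p^4$. After multiplication by $m_\alpha^2$, each integral on the right is $O(\|a\|_{L^\infty}^2E_k)$. By Lemmas \ref{lemcore} and \ref{lemdecay}, $\|a\|_{L^\infty}^2\lesssim\ep_1^2(t\ell)^{-1}$. The boundary term is absorbed, and the others give the last term in \eqref{low}. The term $\nabla^\perp(w^3)$ is treated in the same way.
\end{proof}

\section{Proof of the Main Results}

\subsection{Existence and the Vanishing Viscosity Limit}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Note that
\[
\int_{t_0}^T\frac{dt}{t\,\ell(t)}\le2+\log\min(T,\mu^{-1}).
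\]
Suppose that either $q_2=q_3=0$, or
\begin{equation}\label{logcond}
\ep_1^2\log\min(T,\mu^{-1})\le1 .
\end{equation}
Then Gronwall's inequality removes the last term of \eqref{low}. Hence $E_{k+n}\lesssim\ep^2t^\gamma$ implies $E_k\lesssim\ep^2t^{\max(\gamma-1/9,\,0)}$. Starting from Proposition \ref{proptop}, we reach the exponent zero in at most $9C_0+1$ steps.

Since $C_0$ and $n$ do not depend on $\kappa$, we may choose $\kappa\ge4n(9C_0+1)$, with $3\kappa/4$ at least the given $k$. We conclude that
\[
E_{3\kappa/4}\le C_*\ep^2\quad\text{on }[t_0,T),
\]
where $C_*\ge1$ is independent of $\ep_1,\mu,T$. With $\ep_1^2=2C_*\ep^2$, this improves \eqref{boot}. A continuity argument and the continuation criterion give existence, and Lemma \ref{lemcore} completes the proof of \eqref{bounds}. Condition \eqref{logcond} holds in both cases of Theorem \ref{thm2}, with $c=1/(2C_*)$.

To prove \eqref{rate}, let $U=\p_\mu u^\mu$ for $\mu>0$. It has zero data and satisfies
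\[
U_{tt}-\nabla\cdot(A\nabla U+\mu\nabla U_tM)=\mu\nabla\cdot G+H,
\]
where $G=\nabla u_t\,DM[\nabla U]$ and $H=\nabla\cdot(\nabla u_tM)$. The field $G$ obeys \eqref{Gcond} with $U$ in place of $\U$. Steps 1--4 of Proposition \ref{proptop} therefore give
\[
\frac d{dt}\mathcal E(U)\le\frac{C_0}t\mathcal E(U)+C\|\theta^{1/2}H\|\,\mathcal E(U)^{1/2}.
\]
Since $\lambda^2\ge1/t$, we have $\|\theta^{1/2}H\|^2\lesssim t\,\mathcal E_\kappa\lesssim\ep^2t^{C_0+1}$. Thus $\|\p U\|\lesssim\ep t^C$. Integration in $\mu$ gives the first estimate in \eqref{rate}. Interpolating it with the $H^2$ bound in \eqref{bounds}, and using the decay, we get
\[
\|\p(u^\mu-u^0)(t)\|_{L^\infty}\lesssim\ep\min\big((\mu t^C)^{1/2},t^{-1/2}\big)\le\ep\mu^{1/(2C+2)}.\qedhere
\]
\end{proof}

\subsection{Necessity of the Null Conditions}

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose \eqref{null} fails. Define $(c,\varphi,q,d)$ to be
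\[
(c_1,p,q_1,2),\qquad(c_1,p,q_2,3)\qquad\text{or}\qquad(c_2,w,q_3,3),
\]
according to which of $q_1,q_2,q_3$ is the first nonzero coefficient. By hypothesis, Lemmas \ref{lemcore} and \ref{lemgood} apply for all time with bounds $O(\ep)$. So does Lemma \ref{lemdecay} when $d=3$.

Fix a ray, and put $V=\sqrt r\,\varphi$, $\sigma=r-ct$ and
\[
L_c=\p_t+c\p_r=t^{-1}(S-\sigma\p_r).
\]
Near the cone, $V$ and its derivatives by $\nabla,S,\Omega$ are $O(\ep)$. In particular $L_c^2V=O(\ep t^{-2}\langle\sigma\rangle^2)$. Take the divergence or the curl of \eqref{N}, and use $\p_t^2-c^2\p_r^2=L_c^2-2c\,\p_rL_c$. By Lemma \ref{lemgood} and \eqref{sob1}, we obtain for $|\sigma|\le2t^{1/16}$
\[
\p_r\Theta=O(\ep t^{-9/8}),\qquad\Theta:=2c\,L_cV+q(ct)^{(1-d)/2}\p_r(V^d).
\]
When $d=2$ there is an additional error $O(\ep^3/t)$, coming from $q_2p^3$.

If $c=c_1$, finite propagation speed gives $\Theta=0$ for $\sigma$ larger than a constant. If $c=c_2$, Lemma \ref{lemdecay} and the Sobolev inequality on the circle give $\int|\sigma\p_rV|^2dr\lesssim\ep^2$ over $t^{1/16}\le\sigma\le2t^{1/16}$. They also give $|SV|\lesssim\ep t^{-1/32}$ there. Hence $\Theta=O(\ep t^{-33/32})$ at some point of that interval. In both cases, integration in $r$ yields, for bounded $\sigma$,
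\begin{equation}\label{burgers}
L_cV+\frac{qd}{2c}(ct)^{(1-d)/2}V^{d-1}\p_rV=O(\ep t^{-33/32}),
\end{equation}
again with the additional error $O(\ep^3/t)$ when $d=2$.

Choose the data and the ray so that the radiation field $\mathcal R(\sigma)$ of the linear wave $\varphi$ is not identically zero. This field is smooth and tends to zero as $|\sigma|\to\infty$ \cite{Hormander}. Thus there are $\sigma'<\sigma''$ with
\[
q\mathcal R(\sigma')^{d-1}>q\mathcal R(\sigma'')^{d-1}.
\]
Take $T_1$ large and then $\ep$ small. At time $T_1$, $V/\ep$ is as close to $\mathcal R$ as we wish at these two points.

Follow the characteristics of \eqref{burgers} from these points, using the slow time $\ep^{d-1}\int_{T_1}^tt'^{\,(1-d)/2}dt'$. On a bounded interval of slow time, $\sigma$ stays bounded along them, and $V/\ep$ changes by $O(T_1^{-1/32}+\ep^2|\log\ep|)$. The rear characteristic therefore gains on the front one at a rate bounded below. Since the slow time is unbounded, they meet at a finite time. This is impossible for integral curves of a smooth vector field.
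\end{proof}

\end{document}
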